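\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\title{\textbf{The Generalized Willmore Conjecture for Products of High-Dimensional Spheres}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guo, Li and Wang conjectured that the M\"obius volume of an embedded $\Sp^k\times\Sp^{n-k}$ in $\Sp^{n+1}$ is minimized by a M\"obius homogeneous product of round spheres. We prove this, together with the equality case, whenever $k$ and $n-k$ exceed an absolute constant. The inequality holds for every closed embedded hypersurface with nonzero $k$-th homology.
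\end{abstract}

\section{Introduction}
Let $x:M^n\to\Sp^{n+1}$ be a hypersurface with trace-free second fundamental form $II^\circ$, and put $\rho^2=\frac n{n-1}|II^\circ|^2$. The \emph{M\"obius metric} $\rho^2dx\cdot dx$ is invariant under the M\"obius group \cite{wang}. So is the \emph{M\"obius volume}, or Willmore functional,
$$W(M)=\int_M\rho^n.$$
The M\"obius homogeneous hypersurfaces are classified by Li, Ma, Wang and Wang in \cite{lmww}. The simplest compact ones, after the round sphere, are products of two spheres.

\begin{Example}
Let $n=k+l$. The \emph{Willmore torus} is
$$T_{k,l}=\Sp^k\big(\sqrt{l/n}\big)\times\Sp^l\big(\sqrt{k/n}\big)\subset\Sp^{n+1}.$$
Its M\"obius volume is $W_{k,l}=(\frac n{n-1})^{n/2}\,l^{k/2}k^{l/2}\,|\Sp^k||\Sp^l|$.
\end{Example}

In \cite{glw}, Guo, Li and Wang proved that $T_{k,l}$ is a stable critical point of $W$. Their \emph{generalized Willmore conjecture} asserts that $W\ge W_{k,l}$ for every embedding of $\Sp^k\times\Sp^l$ in $\Sp^{n+1}$. For $n=2$ this is the Willmore conjecture, proved by Marques and Neves \cite{mn} and recently extended to all codimensions by Ni and Wang \cite{nw}. In higher dimensions, H.~Li \cite{li} characterized $T_{k,l}$ among critical points by a pinching condition. Lower bounds for related functionals in terms of Betti numbers were given by Pinkall \cite{pi} and by Onti and Vlachos \cite{ov}. We know of no published proof of any case with $n\ge3$.

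Our main result is the following.

\begin{Theorem}\label{main}
There is an absolute constant $k_0$ with the following property. Let $k,l\ge k_0$ and $n=k+l$. Let $M\subset\Sp^{n+1}$ be a closed connected embedded hypersurface with $H_k(M)\ne0$ over some field. Then
$$W(M)\ge W_{k,l},$$
and equality holds if and only if $M$ is M\"obius equivalent to $T_{k,l}$.
\end{Theorem}

No symmetry is assumed, and the ratio $k/l$ is arbitrary. Thus in each dimension the conjecture holds for all but at most $2k_0$ values of $k$. The proof gives no numerical value for $k_0$, and it does not treat a factor of dimension below $k_0$.

A homology class defines a min--max function $\tau$ on $\Sp^{n+1}$ with $|\nabla\tau|=1$. Its gradient lines correspond to pencils of spheres tangent to $M$, and $W(M)$ bounds the area of its level sets. For $T_{k,l}$ the largest level set is a minimal Clifford hypersurface. There are two difficulties. This Clifford hypersurface does not have least area when $|k-l|>1$, so min--max theory alone misses the sharp constant. Also, the gradient lines of $\tau$ may collide before they reach their focal points.

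We use min--max theory only asymptotically, to show that such collisions are rare. This step depends on the recent solution of the Solomon--Yau conjecture in the preprint \cite{sy}. The sharp constant then comes from an exact identity that compares $\tau$ with a quadratic form.

Several ideas are borrowed. The count of critical points goes back to Chern and Lashof \cite{cl}. The family in Section 6 is modelled on the canonical family of \cite{mn}, and we treat it by the phase-transition method of Guaraco \cite{gu}. The balancing in Section 7 is Hersch's argument \cite{he}. Disintegration along gradient lines is familiar from needle decompositions \cite{kl}.

Section 2 collects the known results that we need, and Section 3 introduces the pointwise invariants. In Section 4 we deduce Theorem \ref{main} from the Stability Theorem \ref{key}. The proof of that theorem occupies Sections 5 to 7.

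\section{Products of spheres and minimal hypersurfaces}

\begin{Proposition}\label{cyclide}
Let $k,l\ge2$, and let $M$ be closed, connected, embedded and not a round sphere. Suppose that at each non-umbilic point $M$ has two principal curvatures, of multiplicities $k$ and $l$. Then $W(M)\ge W_{k,l}$, with equality only for the M\"obius images of $T_{k,l}$.
\end{Proposition}

\begin{proof}
On the non-umbilic set the M\"obius principal curvatures are constant and multiple, so the Codazzi equation forces the M\"obius form to vanish (see \cite[Section 6]{lmww}). By \cite{llwz}, each component of this set is M\"obius equivalent to an open part of a standard $\Sp^j\times\Sp^{n-j}$, $\Sp^j\times\R^{n-j}$ or $\Sp^j\times\mathbb H^{n-j}$. On each of these the light-cone lift $\rho(1,x)$ stays away from $0$. Hence $\rho$ is bounded below on the component, which is therefore all of $M$. By compactness $M$ is equivalent to $\Sp^k(r)\times\Sp^l(\sqrt{1-r^2})$. Its M\"obius volume is a constant times $r^{-l}(1-r^2)^{-k/2}$, which is least exactly when $r^2=l/n$.
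\end{proof}

The minimal Clifford hypersurface $\Sp^k(\sqrt{k/n})\times\Sp^l(\sqrt{l/n})$ has area
$$A_{k,l}=|\Sp^n|\,\frac{d_kd_l}{d_n},\qquad d_j=|\Sp^j|\Big(\frac j{2\pi e}\Big)^{j/2}.$$
The numbers $d_j$ decrease to $\sqrt2$ \cite{st}. Hence
\begin{equation}\label{sqrt2}
A_{k,l}>\sqrt2\,|\Sp^n|,\qquad A_{k,l}/|\Sp^n|\to\sqrt2\quad\text{as }k,l\to\infty .
\end{equation}

\begin{Theorem}[\cite{sy}]\label{SY}
A closed connected minimal hypersurface of $\Sp^{j+1}$, $j\ge2$, that is not totally geodesic has area at least $\min_{0<i<j}A_{i,j-i}$.
\end{Theorem}

\begin{Corollary}\label{gap}
A nonzero stationary integral $j$-varifold in $\Sp^{j+1}$ of mass less than $\sqrt2\,|\Sp^j|$ is an equator of multiplicity one.
\end{Corollary}

\begin{proof}
We argue by induction on the dimension of the cone over the varifold. A one-dimensional stationary integral cone of density less than $3/2$ is a line. In general, a tangent cone at a nonzero point splits off a line and has density less than $\sqrt2$, so it is a hyperplane of multiplicity one. By Allard's theorem \cite{al} the varifold is smooth. Now apply Theorem \ref{SY} and \eqref{sqrt2}; the case $j=1$ is clear.
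\end{proof}

Let $\mathcal E_\epsilon(u)=\frac38\int\big(\epsilon|\nabla u|^2+\epsilon^{-1}(1-u^2)^2\big)$ be the Allen--Cahn energy on a fixed round sphere. As usual, the potential is modified for $|u|>2$ so that it grows quadratically.

\begin{Theorem}[\cite{gu,ht,mo}]\label{AC}
The functional $\mathcal E_\epsilon$ is $C^1$ on $H^1$ and satisfies the Palais--Smale condition. Suppose $\epsilon\to0$ and $\mathcal E_\epsilon(u_\epsilon)\to a<\infty$. Then a subsequence of $u_\epsilon$ converges in $L^1$ to $2\cdot1_K-1$, where $K$ has perimeter at most $a$. If the $u_\epsilon$ are critical points, then $a$ is the mass of a stationary integral varifold of codimension one.
\end{Theorem}

\section{M\"obius invariants of the pencil of tangent spheres}
From now on $k\le l$ and $k$ is large. The letter $C$ denotes absolute constants, and $o(1)$ refers to $k\to\infty$, uniformly in $l$.

Fix a unit normal $\nu$ and a non-umbilic point $x$, with principal curvatures $\lambda_1\le\dots\le\lambda_n$. Put
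$$c(x)=(k/l)^{(k-l)/2}\big(|II^\circ|^2/n\big)^{n/2},\qquad d\mu=c(x)\,dx/A_{k,l}.$$
Then $\mu$ is a multiple of the M\"obius volume measure, and
$$\mu(M)=W(M)/W_{k,l}.$$
Let $P(t)=P_x(t)$ equal $c^{-1}\prod_i|t-\lambda_i|$ on $(\lambda_k,\lambda_{k+1})$ and $0$ elsewhere. Define $\Delta(x)$ and $Q(x)$ by
$$e^{-\Delta}=\max P,\qquad Q=c^{-1}\max_{[\lambda_{k+1},\lambda_{k+2}]}\prod_i|t-\lambda_i|.$$
We regard $t$ as the curvature of a sphere tangent to $M$ at $x$. A M\"obius transformation changes $t$ and all $\lambda_i$ by one affine map. So $\Delta$, $Q$ and the value of $P$ on a tangent sphere are M\"obius invariants.

Let $\lambda_-$ be the mean of the first $k$ principal curvatures and $\lambda_+$ the mean of the others. Put $a_0=\frac kn(\lambda_+-\lambda_-)$ and $b_0=\frac ln(\lambda_+-\lambda_-)$. The \emph{model} of $P$ is
$$\bar P(t)=\Big(\frac{t-\lambda_-}{a_0}\Big)_+^k\Big(\frac{\lambda_+-t}{b_0}\Big)_+^l=P_0\Big(\kappa t+\frac z{\sqrt{2n}}\Big),$$
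where $P_0(t)=(1+t\sqrt{l/k})_+^k(1-t\sqrt{k/l})_+^l$. This defines $\kappa(x)>0$ and $z(x)\in\R$, which are not invariants. On $T_{k,l}$, suitably oriented, $P=P_0$. We have
\begin{equation}\label{gauss}
P_0(\sigma/\sqrt{2n})\to e^{-\sigma^2/4}\quad\text{uniformly on $\R$, with all derivatives.}
\end{equation}

\begin{Lemma}\label{alg}
We have $\Delta\ge0$ and $Q\le3$. If $\Delta\le1$, then
\begin{enumerate}
\item[(i)] $a_0^{-2}\sum_{i\le k}(\lambda_i-\lambda_-)^2+b_0^{-2}\sum_{i>k}(\lambda_i-\lambda_+)^2\le C\Delta$;
\item[(ii)] $\sup|P-e^{-\Delta}\bar P|+Q\le o(1)\Delta$;
\item[(iii)] $a_0\big|\frac P{t-\lambda_i}-\frac{\bar P}{t-\lambda_-}\big|\le C\sqrt\Delta$ for $i\le k$, and $b_0\big|\frac P{\lambda_i-t}-\frac{\bar P}{\lambda_+-t}\big|\le C\sqrt\Delta$ for $i>k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $|II^\circ|^2\ge\frac{kl}n(\lambda_+-\lambda_-)^2$, we have $c\ge a_0^kb_0^l$. The AM--GM inequality gives $cP\le a_0^kb_0^l\bar P$, so $\Delta\ge0$. The same argument bounds $\prod|t-\lambda_i|$ on $[\lambda_j,\lambda_{j+1}]$ by $(\frac j{n-j})^{j-n/2}(|II^\circ|^2/n)^{n/2}$. The coefficient increases with $|j-n/2|$. Hence $Q\le1$ if $k<l$, and $Q\le\frac{k+1}{k-1}$ if $k=l$.

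Let $\Delta\le1$ and $\psi(y)=y-\log(1+y)$. At the maximum point $t_*$ of $P$, write $|t_*-\lambda_i|=a_0(1+y_i)$ for $i\le k$ and $|t_*-\lambda_i|=b_0(1+y_i)$ for $i>k$. Then $\sum y_i=0$, so $\sum\psi(y_i)\le\Delta$. Thus $y_i>-0.9$ and $\sum y_i^2\le C\Delta$. This gives (i).

For $\lambda_-<t<\lambda_+$ put $x_i=(\lambda_\mp-\lambda_i)/(t-\lambda_\mp)$, using $\lambda_-$ for $i\le k$ and $\lambda_+$ for $i>k$. Then $\sum x_i=0$ and
$$cP=a_0^kb_0^l\,\bar P\,\Theta,\qquad \Theta=\prod(1+x_i)_+,\qquad 0\le1-\Theta\le4\sum x_i^2 .$$
Write $t=\lambda_-+a_0(1+y)$, so that $\bar P=(1+y)^k(1-ky/l)^l$. Fix a small $\epsilon>0$. On $|y|\le\epsilon$ the function $\log\Theta=-\sum\psi(x_i)$ is $O(\Delta)$ and varies by $O(\epsilon\Delta)$. On $|y|\ge\epsilon$ we have $\bar P=o(1)$, and (i) gives
$$\bar P\sum x_i^2\le C\Delta\,\bar P\big((1+y)^{-2}+(1-ky/l)^{-2}\big)=o(1)\Delta .$$
So $P$ is within $o(1)\Delta$ of a constant multiple of $\bar P$. Comparing maxima identifies the constant.

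For $t\in[\lambda_{k+1},\lambda_{k+2}]$ write $t=\lambda_-+a_0+ub_0$, so that $u\ge1/20$. We have $(\lambda_{k+2}-\lambda_{k+1})^2\le C\Delta b_0^2$. Applying AM--GM to the first $k$ factors and to the last $l-2$ gives
$$Q\le C\Delta\max_u\,e^{ul}(1-u+C/l)^{l-2}=o(1)\Delta .$$
This proves (ii). Finally, define $\Theta/(1+x_i)$ to be $0$ where $\Theta=0$. It lies in $[0,e]$ and differs from $1$ by at most $C(\sum x_j^2)^{1/2}$. Together with (i) this gives (iii).
\end{proof}

\begin{Lemma}\label{hs}
At every non-umbilic point, $\int\big(\sum_i(t-\lambda_i)^{-2}\big)^{1/2}P(t)\,dt\le C$.
\end{Lemma}

\begin{proof}
The integral is invariant under affine changes of $t$. So we may assume $P=e^{-\Delta}\prod(1+u_it)$ with $\sum u_i=0$ and $\sum u_i^2=1$. The integrand is then at most $\max_i\prod_{j\ne i}(1+u_jt)$. Use $\psi(y)\ge y^2/(2+2|y|)$, and treat the cases $u_it\ge0$ and $-1\le u_it\le0$ separately. Each product is at most $e^{3/2}\exp(-t^2/(2+2|t|))$.
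\end{proof}

\section{The proof of the main theorem}
The key result is the following.

\begin{Theorem}[Stability Theorem]\label{key}
There are $k_0$ and $c_0>0$ with the following property. Let $k_0\le k\le l$. Let $\Omega\subset\Sp^{n+1}$ be a smooth compact domain with $H_k(\Omega)\ne0$, and orient $M=\partial\Omega$ by the inner normal. Then
\begin{equation}\label{stab}
\mu(M)\ge1+c_0\int_M(1-e^{-\Delta})\,d\mu .
\end{equation}
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Poincar\'e duality we may assume $k\le l$. By the Mayer--Vietoris sequence, one of the two domains bounded by $M$ has nonzero $k$-th homology. Hence $W(M)\ge W_{k,l}$. If equality holds, then $\Delta=0$ at all non-umbilic points. Lemma \ref{alg}(i) and Proposition \ref{cyclide} show that $M$ is equivalent to $T_{k,l}$.
\end{proof}

It remains to prove Theorem \ref{key}. Both sides of \eqref{stab} are continuous in the $C^2$ topology, and a defining function of $\Omega$ can be approximated by polynomials. So if the theorem fails, there is a sequence of smooth \emph{semialgebraic} domains with $k\to\infty$ and
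\begin{equation}\label{contra}
\mu(M)<1+o(1)\int_M(1-e^{-\Delta})\,d\mu .
\end{equation}
In particular $\mu(M)\le1+o(1)$. We fix such a sequence, suppress its index, and pass to subsequences freely. Convergence \emph{in measure} refers to the measures $\mu$.

\section{The min--max function and its segments}
Put $\theta_i=\arctan\lambda_i$. For $|s|<\pi/2$ let
$$p(x,s)=\sin s\,x+\cos s\,\nu(x),\qquad f_x(s)=P_x(\tan s)\cos^ns .$$
The Jacobian of $(x,s)\mapsto p(x,s)$ is $\cos^ns\prod|\tan s-\lambda_i|$.

Call $p\notin M\cup(-M)$ \emph{generic} if $\la p,\cdot\ra$ is a Morse function on $M$ with distinct critical values. Almost every $p$ is generic. Write $B(p,s)=\{\la p,\cdot\ra\le\sin s\}$, which is a round ball. For generic $p$ and $1\le j\le n$, the set $\Omega\cap B(p,s)$ acquires a $j$-cell exactly when $p=p(x,s)$ with $\theta_j<s<\theta_{j+1}$; here $\theta_{n+1}=\pi/2$. Integrating the number of $k$-cells over $p$ gives
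$$\dim H_k(\Omega)\le\mu(M)A_{k,l}/|\Sp^n|<2 .$$
Thus $\dim H_k(\Omega)=1$. Say that a ball $B$ \emph{carries the class} if $H_k(\Omega\cap B)\to H_k(\Omega)$ is onto, and define
$$\tau(p)=\inf\{s:B(p,s)\text{ carries the class}\}.$$
Inclusion of balls shows that $\tau$ is $1$-Lipschitz. Hence the \emph{segment}
$$I_x=\{s\in(\theta_k,\theta_{k+1}):\tau(p(x,s))=s\}$$
is an interval, possibly empty. Its ends are denoted by $\beta(x)\le\beta^+(x)$. A generic $p$ equals $p(x,s)$ for exactly one pair with $s\in I_x$. Therefore
\begin{equation}\label{area}
\int_{\Sp^{n+1}}g=A_{k,l}\int_M\int_{I_x}g(p(x,s))f_x(s)\,ds\,d\mu .
\end{equation}
At such a point $\nabla\tau=\partial_sp$ is a unit vector. The Hessian $\nabla^2\tau$ vanishes on $\nabla\tau$ and has eigenvalue $\cot(s-\theta_i)$ on the $i$-th principal direction $E_i$ of $M$.

The function $\sin\tau$ is a continuous selection among finitely many critical values, so it is semialgebraic. We use the following standard consequences of cell decomposition \cite{bcr}. The function $\tau$ is analytic off a set of dimension $n$. Off a set of dimension $n-1$, its gradient has continuous one-sided limits. Finally $\nabla\tau$ has bounded variation, and the singular part of $\nabla^2\tau$ is a jump term of rank one.

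\begin{Lemma}\label{gauge}
The set of tangent spheres given by $I_x$ is M\"obius invariant. For $\zeta$ in the open unit ball of $\R^{n+2}$, let $\tau_\zeta$ be the min--max function of the image of $\Omega$ under the M\"obius dilation that sends $0$ to $\zeta$. This family extends continuously, in $C^0$ and in $H^1$, to $|\zeta|=1$, with $\sin\tau_\zeta=\la\cdot,\zeta\ra$ there.
\end{Lemma}

\begin{proof}
The balls $B(p,\tau(p))$ form the boundary of the set of balls that carry the class. This gives the invariance, and the continuity for $|\zeta|<1$. By compactness, all sufficiently small balls fail to carry the class, while the closures of their complements carry it. Let $\zeta\to\zeta_0\in\Sp^{n+1}$. The preimage of a ball that avoids $\zeta_0$ becomes small. The preimage of a ball that contains $\zeta_0$ in its interior has small complement. This gives the limit. Since all gradients have unit length, uniform convergence implies convergence in $H^1$.
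\end{proof}

The next two lemmas control the two ends of the segments.

\begin{Lemma}\label{morse}
For every nondecreasing function $\omega\ge0$,
$$\int_{\{|I_x|>0\}}\int_{\beta^+}^{\pi/2}\omega f_x\,ds\,d\mu\le\int_MQ\,d\mu\int_{-\pi/2}^{\pi/2}\omega\cos^ns\,ds .$$
\end{Lemma}

\begin{proof}
For almost every $x$ with $|I_x|>0$, there is $s_0\in I_x$ with $p(x,s_0)$ generic. Write $\Omega_s=\Omega\cap B(p(x,s),s)$; these sets increase with $s$. For $\theta_k<s<\theta_{k+1}$, the group $H_k(\Omega_s,\Omega_s\setminus\{x\})$ is generated by a small disc in $M$ tangent to $E_1,\dots,E_k$. The map from $H_k(\Omega_s)$ to this group is nonzero for $s=s_0$, and hence for $s_0\le s<\theta_{k+1}$.

Now let $\beta^+<s<\theta_{k+1}$, with $p=p(x,s)$ generic. Then $\tau(p)<s$, and the cell at $x$ creates a new class. So it raises by one the dimension of the kernel of $H_k(\Omega\cap B(p,\cdot))\to H_k(\Omega)$. This dimension is finally $0$. It drops only at $(k+1)$-cells, and by at most one at each. Hence above any level there are at least as many $(k+1)$-cells as points $x$ of this kind. Sum with the weight $\omega$ and integrate over $p$.
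\end{proof}

\begin{Lemma}\label{fan}
Let $\mathcal B=\{x:|I_x|>0,\ \beta>\theta_k\}$. There is an involution $x\mapsto x^*$, defined almost everywhere on $\mathcal B$, that preserves $\beta$ and the measure $f_x(\beta)\,d\mu$. Let $0<h<\pi/2$, and let $\mathcal B'\subset\mathcal B$ be an invariant set on which $|I_x|>h$. Then
$$\int_M\int_{I_x\cap[\beta,\beta+h]}f_x\,ds\,d\mu\ \ge\ \tan h\int_{\mathcal B'}f_x(\beta)\Big(1+\log\frac{f_x(\beta+h)}{\Lambda_xf_x(\beta)}\Big)d\mu,$$
where $\Lambda_x=1+\tan h\cdot\max\{\tan h,\cot(\beta-\theta_k)\}$.
\end{Lemma}

\begin{proof}
Near almost every point of $\mathcal B$, the map $x\mapsto p(x,\beta(x))$ parametrizes a hypersurface $\Sigma$ transverse to $e=\partial_sp$. Let $\mathbf n$ be its unit normal. On one side of $\Sigma$ the limit of $\nabla\tau$ is $e$. The limit $e^*$ from the other side is a unit vector with the same tangential part. Gradient lines of $\tau$ are geodesics, so $e^*=e$ would prolong $I_x$ below $\beta$. Thus $e^*$ is the mirror image of $e$. The geodesics leaving $\Sigma$ in the direction $e^*$ fill an open set, so almost all of them are segments $I_{x^*}$ that begin on $\Sigma$. For both families, $A_{k,l}f_x(\beta)\,d\mu$ is the flux $|\la e,\mathbf n\ra|\,d\Sigma$. This gives the involution.

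For $q\in\R^{n+2}$, consider the maximum over $p\in\Sp^{n+1}$ of $\la p,q\ra\exp(-\tau(p)\tan h)$. It is a convex homogeneous function of $q$, so the maximum point is unique for almost every direction $q$. Suppose $s,s+h\in I_x$ and $q=p(x,s+h)$. Then $p(x,s)$ is a maximum point. Indeed $\tau\ge s+h-r$ at distance $r$ from $q$, and $\cos r\,\exp(r\tan h)$ is largest at $r=h$.

In particular, for $x\in\mathcal B'$ the point $p=p(x,\beta)$ is a maximum point for each of the vectors
$$q=\cos h\,p+\sin h\,\big((1-u)e+ue^*\big),\qquad 0\le u\le1 .$$
Up to null sets, $(p,u)\mapsto q/|q|$ is therefore injective and misses all points $p(x,s)$ with $s\in I_x$ and $s>\beta+h$. By \eqref{area}, its image has volume at most $A_{k,l}$ times the left side of the asserted inequality.

Since $|q|\le1$, the Jacobian of this map is at least
$$|\det(q,dq)|=2|\la e,\mathbf n\ra|\sin h\,\cos^{n+1}h\ \det\big(((1-u)Z+uZ^*)|_{T\Sigma}\big).$$
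Here $Z=\mathrm{Id}+\tan h\,\nabla^2\tau+\tan^2h\;e\otimes e$, and $Z^*$ is the same form on the other side. The form $Z$ is positive definite. Its largest eigenvalue is $\Lambda_x$, and $\cos^{n+2}h\,\det Z=f_x(\beta+h)/f_x(\beta)$. By interlacing, $\det(Z|_{T\Sigma})\ge\det Z/\Lambda_x$. Now use the concavity of $\log\det$ and the inequality $y\ge1+\log y$. Integrating in $u$ and over $\Sigma$ finishes the proof.
\end{proof}

In the remaining sections we use the variable $\sigma=\sqrt{2n}\,s$ for $f_x$, $I_x$, $\beta$ and $\beta^+$. We write $\E$ for the average over $\Sp^{n+1}$. By \eqref{sqrt2} and \eqref{area},
\begin{equation}\label{disint}
\E g=\gamma\int_M\int_{I_x}g\,f_x\,d\sigma\,d\mu,\qquad \gamma\to(2\pi)^{-1/2},\qquad f_x\le e^{-\sigma^2/4}.
\end{equation}
When $\Delta\le1$ and $\kappa$ is bounded, $f_x$ is uniformly close to $e^{-\Delta}\hat f_{\kappa,z}$, where
$$\hat f_{\kappa,z}(\sigma)=\exp\big(-\tfrac14(\kappa\sigma+z)^2-\tfrac14\sigma^2\big).$$
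The function $(2\pi)^{-1/2}\hat f_{\kappa,z}$ is $e^{-Vz^2/8}\sqrt V$ times the normal density with variance and mean
\begin{equation}\label{Vy}
V=2/(1+\kappa^2),\qquad y=-\kappa zV/2 .
\end{equation}

\section{Most segments are almost complete}
Let $P^I_x(t)$ equal $P_x(t)$ on the tangent spheres given by $I_x$, and $0$ elsewhere. In this section we prove the following M\"obius invariant statement.

\begin{Proposition}\label{complete}
We have $\mu(M)\to1$. Moreover $\Delta\to0$ and $\sup_t(P_x-P_x^I)\to0$ in measure.
\end{Proposition}

\subsection{A min--max family}
We bend the level sets of $\tau$ slightly, using one extra dimension. Let $\eta>0$ be small. For $\xi\in\Sp^2$ with $\xi_1\ge0$, let $C_\xi$ be the plane curve
$$\xi_0+\xi_1\big(X+\tfrac12\eta Y^2\big)+\xi_2Y=0 .$$
Give its arclength the weight $(2\pi)^{-1/2}e^{-(X^2+Y^2)/2}$, and let $\mathfrak m_\xi$ be the image of this measure under $\sigma=\sqrt2X$.

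\begin{Lemma}\label{parab}
As $\eta\to0$, the total mass satisfies $|\mathfrak m_\xi|\le1+\eta^2/4+o(\eta^2)$, uniformly in $\xi$. Suppose also that $|\mathfrak m_\xi|\ge1-\eta^2$. Then along a subsequence there are numbers $\varsigma\in[\eta,1]$ such that, under $\mathfrak m_\xi/|\mathfrak m_\xi|$, the variable $\sigma/\varsigma$ converges in law. The limit has no atoms, is unbounded below, and has variance at least $1$.
\end{Lemma}

\begin{proof}
Write the curve as a graph over its tangent line at the point nearest to the origin. Let $\alpha\in[-\pi/2,\pi/2]$ be the angle of this line with the $Y$-axis. For $|r|\le\eta^{-1/10}$ the height is $H(r)=d-\frac12\eta'r^2+O(\eta^2|r|^3)$, where $\eta'=\eta\cos^3\alpha$. The rest of the curve is negligible. We may assume $d\to0$, since otherwise the mass stays below $1$. Expanding $e^{-H^2/2}(1+H'^2)^{1/2}$ gives
$$|\mathfrak m_\xi|=1+\tfrac14\eta'^2-\tfrac12(d-\tfrac12\eta')^2+o(\eta^2+d^2).$$
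This proves the first claim, and shows that $d=O(\eta)$ under the second hypothesis. Now $X=r\sin\alpha+H(r)\cos\alpha$, and $r$ is asymptotically standard normal. If $\alpha=O(\eta)$, take $\varsigma=\eta$; the limit has the form $\sqrt2(d'+a'r-r^2/2)$. If $|\alpha|/\eta\to\infty$, take $\varsigma=|\sin\alpha|$; the limit has the law of $\sqrt2\,r$.
\end{proof}

\begin{Lemma}\label{minmax}
Fix a small $\eta>0$. After a M\"obius transformation of $\Omega$, there is $\xi$ with
$$\int_M\int P^I_x(\sigma/\sqrt{2n})\,d\mathfrak m_\xi(\sigma)\,d\mu\ge1-o(1).$$
\end{Lemma}

\begin{proof}
Extend the family of Lemma \ref{gauge} to $1\le|\zeta|\le2$ by $\tau_\zeta=\tau_{\zeta/|\zeta|}$. On this collar replace $\eta$ by $(2-|\zeta|)\eta$. Define
$$\pi_\zeta:\Sp^{n+2}\to\R^2,\qquad(\cos\alpha\;p,\ \sin\alpha)\mapsto(X,Y)=\sqrt n\,(\cos\alpha\sin\tau_\zeta(p),\ \sin\alpha).$$
This map is $\sqrt n$-Lipschitz. By \eqref{area}, it sends the volume measure to
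$$n^{-1}|\Sp^n|\,J_\zeta(t)\,\Big(1-\frac{X^2+Y^2}n\Big)_+^{(n-1)/2}dX\,dY,\qquad t=\frac X{\sqrt{n-X^2-Y^2}} .$$
Here $J_\zeta=A_{k,l}|\Sp^n|^{-1}\int P_x^I\,d\mu$, computed for the transformed domain, if $|\zeta|<1$. On the collar $J_\zeta=1$. Each $P^I_x$ is unimodal, so the $J_\zeta$ are uniformly bounded and have uniformly bounded variation. Put
$$\mathcal L(\zeta,\xi)=\frac{|\Sp^n|}{\sqrt n\,|\Sp^{n+1}|}\int_{C_\xi}J_\zeta(t)\Big(1-\frac{X^2+Y^2}n\Big)_+^{(n-1)/2}.$$
We claim that $\sup\mathcal L\ge\sqrt2$.

To prove this, fix $n$. Let $d_\xi$ be the signed distance to $C_\xi$, and put
$$u_{\zeta,\xi}=\tanh\big(d_\xi\circ\pi_\zeta/(\epsilon\sqrt n)\big).$$
This is a continuous family in $H^1(\Sp^{n+2})$, parametrized by an $(n+4)$-ball. Off the collar, $t$ has no atoms on $C_\xi$. With the bound on the variation of $J_\zeta$, this gives
$$\limsup_{\epsilon\to0}\ \max\mathcal E_\epsilon(u_{\zeta,\xi})\le|\Sp^{n+1}|\sup\mathcal L .$$
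On the boundary of the parameter ball, $|\zeta|=2$ or $\xi_1=0$. There $u_{\zeta,\xi}$ is a function of the affine function with coefficients $(\xi_0,\sqrt n\,\xi_1\zeta/2,\sqrt n\,\xi_2)$, and has the same sign. So its energy is at most $|\Sp^{n+1}|+o_\epsilon(1)$. Moreover, its moments against $1$ and the coordinates form a vector in $\R^{n+4}$ whose product with that coefficient vector is positive. Hence the moment map has degree $\pm1$ on the boundary.

Every family with these boundary values therefore contains a function whose moments all vanish. A set of half volume with barycenter $0$ is not a hemisphere, so its perimeter exceeds $|\Sp^{n+1}|$. By Theorem \ref{AC}, the lower limit of the min--max values as $\epsilon\to0$ exceeds $|\Sp^{n+1}|$. These values are thus critical for small $\epsilon$. We obtain a stationary integral varifold with mass in $(|\Sp^{n+1}|,\,|\Sp^{n+1}|\sup\mathcal L]$. Corollary \ref{gap} proves the claim.

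Now let $k\to\infty$. Remove $J_\zeta$ from the measure that defines $\mathcal L$, and take the image under $\sqrt{2n}\,t$. Its distribution function converges to that of $\mathfrak m_\xi$, uniformly in $\xi$ and $\sigma$. On the collar $\mathcal L\le1+O(\eta^2)+o(1)<\sqrt2$, by Lemma \ref{parab}. So the supremum is approached with $|\zeta|<1$, and \eqref{sqrt2} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{complete}}
Let $\eta\to0$ so slowly that each error below that is $o(1)$ for fixed $\eta$ is $o(\eta^3)$. Use the position and the $\xi$ given by Lemma \ref{minmax}, and put
$$L(x)=1-|\mathfrak m_\xi|^{-1}\int P_x^I(\sigma/\sqrt{2n})\,d\mathfrak m_\xi\in[0,1].$$
Lemmas \ref{parab} and \ref{minmax} give $|\mathfrak m_\xi|\ge1-\eta^2$, $\mu(M)\to1$, and
\begin{equation}\label{loss}
\int L\,d\mu\le\tfrac14\eta^2+o(\eta^2).
\end{equation}
In this subsection constants may depend on the limit law in Lemma \ref{parab}.

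Let $\mathcal G=\{L\le c_1\}$ for a small constant $c_1$. Then $\mu(M\setminus\mathcal G)=O(\eta^2)$. On $\mathcal G$, Lemma \ref{alg}(ii), \eqref{gauss} and Lemma \ref{parab} give
$$\Delta+z^2+\kappa^2\varsigma^2\le CL+o(\eta^3),\qquad |I_x|>h:=c_2\eta,$$
for some $c_2>0$. Hence $\Delta\to0$ in measure, $\int_{\mathcal G}\kappa^2d\mu=O(1)$, and $\int_{\mathcal G}z^2d\mu=O(\eta^2)$. Where $L\le\eta$, the variance bound gives more precisely $L\ge(1-o(1))\kappa^2\eta^2/4-o(\eta^3)$. Consequently
\begin{equation}\label{kappa}
\text{every limit law of $\kappa^2$ under $\mu$ has mean at most $1$.}
\end{equation}
Since the limit in Lemma \ref{parab} is unbounded below, \eqref{loss} also gives, for each fixed $K$,
\begin{equation}\label{shallow}
\mu\{x\in\mathcal G:\beta\ge-K\eta\}\le C_K\eta^2 .
\end{equation}

Put $\mathcal G_1=\{x\in\mathcal G:|\beta|\le1/\eta\}$ and $\mathcal G_2=\{x\in\mathcal G_1:x^*\in\mathcal G\}$. Write $\hat f=e^{-\Delta}\hat f_{\kappa,z}$. On $\mathcal G_1$ we have $\kappa\le C/\eta$, so $f_x=(1+o(\eta^3))\hat f$ for $|\sigma|\le2/\eta$. The focal point $\theta_k$ lies at $\sigma\le-\eta\sqrt k/C$. Thus $\mathcal G_1\subset\mathcal B$ and $\Lambda_x=1+o(\eta^3)$.

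Apply Lemma \ref{fan} to $\mathcal G_2$ with step $h/\sqrt{2n}$. Both $|\hat f''|$ and $|(\log\hat f)''|$ are at most $C(1+\kappa^2)$. Taylor expansion gives
$$\int_{\mathcal G_1}\Big(h\hat f(\beta)+\frac{h^2}2\hat f'(\beta)\Big)d\mu\ \ge\ \int_{\mathcal G_2}\big(h\hat f(\beta)+h^2\hat f'(\beta)\big)d\mu-O(\eta^3).$$
The involution maps $\mathcal G_1\setminus\mathcal G_2$ into $M\setminus\mathcal G$, so $\int_{\mathcal G_1\setminus\mathcal G_2}\hat f(\beta)\,d\mu=O(\eta^2)$. Since $|\hat f'|\le C(1+\kappa)\hat f^{1/2}$, the Cauchy--Schwarz inequality bounds the integral of $|\hat f'(\beta)|$ over this set by $O(\eta)$. It follows that
$$\int_{\mathcal G_1}\hat f'(\beta)\,d\mu\le C\eta .$$
By \eqref{shallow} and Cauchy--Schwarz, the part with $\beta\ge0$ contributes $O(\eta)$. Also $2\hat f'(\beta)=-((1+\kappa^2)\beta+\kappa z)\hat f(\beta)$ and $\int_{\mathcal G}|\kappa z|\,d\mu=O(\eta)$. We conclude that
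$$\int_{\mathcal G_1\cap\{\beta<0\}}|\beta|\,\hat f(\beta)\,d\mu\le C\eta .$$
For fixed $R$, the part of $\mathcal G$ where $\kappa\le R$ and $-R\le\beta\le-K\eta$ therefore has measure at most $C_R/K$. Together with \eqref{shallow}, this shows that $\beta\to-\infty$ in measure.

By Lemma \ref{alg}, $\int Q\,d\mu\to0$. So Lemma \ref{morse} shows that $\beta^+\to\infty$ in measure. Now \eqref{disint} with $g=1$ gives
$$\int\sqrt{2/(1+\kappa^2)}\,d\mu\to1 .$$
The integrand is a strictly convex decreasing function of $\kappa^2$. By \eqref{kappa} and Jensen's inequality, $\kappa\to1$ in measure. Since $z\to0$ and both ends of $I_x$ tend to infinity in measure, the proposition follows.\qed

\section{Proof of the Stability Theorem \ref{key}}
Multiply the metric of $\Sp^{n+1}$ by $2n$, and let $\nabla$ and $\mathsf L$ be the new gradient and Laplacian. Then $T=\sqrt{2n}\,\tau$ has $|\nabla T|=1$. The eigenvalue of $-\mathsf L$ is $\lambda_*=(n+2)/n$ in degree two, and at least $\frac32\lambda_*$ in higher degrees. The Ricci curvature is $1/2$, so the logarithmic Sobolev inequality holds with an absolute constant \cite{bgl}. In particular, \emph{the squares of functions bounded in $H^1$ are uniformly integrable}, independently of $n$.

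\subsection{The balanced position}
Let $\vartheta=\arcsin\sqrt{k/n}$, $r_0=\frac{k+1}{n+2}$ and $N=\sqrt{n^3/(2kl)}$. Put
$$\chi(\sigma)=N\big(\sin^2(\vartheta+\sigma/\sqrt{2n})-r_0\big),\qquad \Gamma(r)=\tfrac2n(Nr_0+r)(N-Nr_0-r).$$
Then $\chi'^2=\Gamma(\chi)$, and
$$\chi(0)=o(1),\quad\chi'(0)=1,\quad|\chi''|\le k^{-1/2},\quad\Gamma(r)=1+o(1)+o(1)r-\tfrac2nr^2 .$$
A \emph{Clifford quadric} is a function $q=N(|\Pi p|^2-r_0)$, where $\Pi$ is an orthogonal projection of rank $k+1$. It satisfies $-\mathsf Lq=\lambda_*q$. It can be written as $\chi(T_0)$, where $|\nabla T_0|=1$ and $T_0$ has density $\gamma f_0$, with $f_0=P_0(\tan s)\cos^ns$. In particular $|\nabla q|^2=\Gamma(q)$.

Define the \emph{defect} of a segment, and the total defect, by
$$d(x)=\min\Big\{1,\ \Delta+(\kappa-1)^2+z^2+\int_{\sigma\notin I_x}(1+\sigma_+^2)f_x\,d\sigma\Big\},\qquad\delta=\int d(x)\,d\mu .$$

\begin{Lemma}\label{bal}
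After a M\"obius transformation there is $m\in\R$ such that $F=\chi(T-m)$ is orthogonal to all affine functions. Moreover $m$, $\delta$ and
$$D=\E|\nabla F|^2-\lambda_*\E F^2\ge0$$
all tend to $0$.
\end{Lemma}

\begin{proof}
In every position the density of $T$ is at most $Ce^{-\sigma^2/4}$. So for $|\zeta|\le1$ the equation $\E F=0$ has a unique solution $m(\zeta)$ in a fixed bounded interval, and $m(\zeta)$ is continuous. For $|\zeta|=1$ the vector $\E[Fp]$ is a positive multiple of $\zeta$. Hence it vanishes for some $|\zeta|<1$.

In this position $D\ge0$. Since $|\nabla F|^2=\Gamma(F)$, we have $D=1-\E(T-m)^2+o(1)$. By Proposition \ref{complete} and \eqref{Vy},
$$1+\frac D2=\int e^{-Vz^2/8}\sqrt V\ \frac{3-V-(y-m)^2}2\,d\mu+o(1).$$
Segments with large $\kappa$ contribute little to either side. The integrand is at most $1$, and it is close to $1$ only if $(V,z,m)$ is close to $(1,0,0)$. The lemma follows.
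\end{proof}

Fix this position. Choose a Clifford quadric $q$ that minimizes $\E|\nabla(F-q)|^2$, and put
$$U=F-q,\qquad\eps^2=\E|\nabla U|^2 .$$
Then $U$ is orthogonal to affine functions, and $D=\eps^2-\lambda_*\E U^2$.

\subsection{The distance to the Clifford quadrics}

\begin{Lemma}\label{hull}
$\eps^2\le C\big(\delta+m^2+|1-\mu(M)|+D\big)$. In particular $\eps\to0$.
\end{Lemma}

\begin{proof}
Write the degree-two component of $F$ as $F_2=N(\la Sp,p\ra-r_0)$, with $S$ symmetric and $\tr S=k+1$. We use the Hilbert--Schmidt norm on matrices. For trace-free $B$, the quantity $\E(N\la Bp,p\ra)^2$ is a fixed multiple of $\|B\|^2$, and the factor is comparable to $1/k$.

The spectral gap gives $\E|\nabla(F-F_2)|^2\le3D$. From $|\nabla F|^2=\Gamma(F)$ and $\E F=0$ we get $D=(\lambda_*+2/n)(\E q^2-\E F^2)$. Hence
\begin{equation}\label{trS}
\tr(S-S^2)\le CkD .
\end{equation}
We show that $S$ is nearly an average of projections of rank $k+1$. Then \eqref{trS} will force these projections to be nearly equal.

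\smallskip
\emph{The Hessian.} Put $s_0=m/\sqrt{2n}-\vartheta$, $a=\sin(s-s_0)$ and $b=\cos(s-s_0)$. Along a segment,
$$p=aY+bY',\qquad Y=p(x,s_0+\pi/2),\quad Y'=p(x,s_0).$$
Extend $\frac12(F/N+r_0)=\frac12a^2$ to a function $u$ on $\R^{n+2}$, homogeneous of degree two. Gaussian integration by parts shows that $S$ is the average of the distributional Hessian of $u$. The Euclidean gradient of $u$ is $aY$. So the absolutely continuous part of the Hessian is $\Pi_x+\sum g_iE_i\otimes E_i$, where $\Pi_x$ is the projection onto the span of $Y,E_1,\dots,E_k$, and
$$g_i=\frac{b\sin\omega_i}{\sin(s-\theta_i)},\quad\omega_i=\theta_i-s_0\qquad(i\le k),$$
$$g_i=\frac{a\sin\omega_i}{\sin(\theta_i-s)},\quad\omega_i=\theta_i-s_0-\frac\pi2\qquad(i>k).$$
Thus $S=\bar\Pi+R$, where
$$\bar\Pi=\E\Pi_x,\qquad R=\int R_x\,d\mu+R^s,\qquad R_x=\gamma\sum_i\Big(\int_{I_x}g_if_x\,d\sigma\Big)E_i\otimes E_i,$$
and $R^s$ comes from the singular part. Taking the trace of the Hessian gives, along the whole interval $(\theta_k,\theta_{k+1})$,
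\begin{equation}\label{trace}
f_x\sum g_i=\frac nN\big((\chi'f_x)'+\lambda_*\chi f_x\big),\qquad \sqrt k\le\frac nN\le\sqrt{2k}.
\end{equation}
Here and below $\chi$ is evaluated at $\sigma-m$.

Let $j(x)$ be the sum of $|\chi'f_x|$ at the two ends of $I_x$. Integration by parts in \eqref{disint} bounds the mass of the singular part of $\mathsf LF$ by $\gamma\int j\,d\mu$. The singular part of the Hessian has rank one. So the trace norm of $R^s$ is at most $C\sqrt k\int j\,d\mu$.

\smallskip
\emph{Arbitrary segments.} The eigenvalue of the Hessian on $E_i$ can also be written as $a^2+ab\cot(s-\theta_i)$. Here $|a|\le C\sqrt{k/n}\,(1+|\sigma|)$, and $\cot(s-\theta_i)=\frac{1+t^2}{t-\lambda_i}-t$ with $t=\tan s$. Lemma \ref{hs} and \eqref{trace} give
\begin{equation}\label{bad}
j\le C,\qquad\|R_x\|+|\tr R_x|\le C\sqrt k .
\end{equation}

\smallskip
\emph{Good segments.} Call $x$ good if $d(x)$ is below a small absolute constant. Put $e=d(x)+m^2$ and $\upsilon=\sqrt{kl}/n$. Define $\omega_\mp$ like $\omega_i$, with $\lambda_\mp$ in place of $\lambda_i$. By Lemma \ref{alg}(i), in each of the two groups of indices,
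$$|\omega_\mp|\le C\upsilon\sqrt e,\qquad\sum(\omega_i-\omega_\mp)^2\le C\upsilon^2e,\qquad\Big|\sum(\omega_i-\omega_\mp)\Big|\le C\upsilon e .$$
Let $r_-=\gamma\int(b/a)f_0$ and $r_+=\g\int(a/b)f_0$, both computed with $m=0$. Since $\int f_0'=0$, we have $kr_-=lr_+=:K$, and $K$ is comparable to $\sqrt{kl}$. We claim that
\begin{equation}\label{gi}
\gamma\int_{I_x}g_if_x=r_\mp\omega_i\big(1+O(\sqrt e)\big),\qquad\int_{\sigma\notin I_x}|g_i|f_x\le Cr_\mp|\omega_i|\sqrt e .
\end{equation}
For $i\le k$, Lemma \ref{alg}(iii) lets us replace $a_0P/(t-\lambda_i)$ by $a_0\bar P/(t-\lambda_-)$. The resulting integral over all $\sigma$, divided by $r_-\omega_i$, is uniformly Lipschitz in $(\kappa,z,m)$. Also $(a_0\bar P/(t-\lambda_-))^2\le C\bar P\le C(P+\Delta)$. So Cauchy--Schwarz bounds the part outside $I_x$. The case $i>k$ is the same.

With $\ell=\omega_+-\omega_-$, it follows that
\begin{equation}\label{good}
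\|R_x\|^2\le Cke,\qquad\tr\big((\mathrm{Id}-2\Pi_x)R_x\big)=K\ell+O(ke).
\end{equation}

Since $f_x$ vanishes at $\theta_k$ and $\theta_{k+1}$, we have $j\le\int_{\sigma\notin I_x}|(\chi'f_x)'|$. On the support of $f_x$ we have $|\chi|\le C\sqrt k\,(1+\sigma_+^2)$. So \eqref{trace} and \eqref{gi} give the first of the bounds
\begin{equation}\label{flux}
j\le C\sqrt k\,e,\qquad j\le C\sqrt e .
\end{equation}
For the second, replace $f_x$ by its model $\bar f=\bar P(\tan s)\cos^ns$, using Lemma \ref{alg}(ii). Then integrate the inequality $|((\chi'\bar f)^2)'|\le C\bar f$ outside $I_x$.

The model $\bar f$ depends only on its two end angles, whose difference is $\pi/2+\ell$. Since $f_0'(0)=0$, shifting both ends of $f_0$ by $\sigma_0$ changes it into
\begin{equation}\label{shift}
f_0(\sigma-\sigma_0)\big(1+O(\sigma_0^2)\big).
\end{equation}
So to first order the mass of $\bar f$ depends only on $\ell$. At $(\kappa,z)=(1,0)$, the $\kappa$-derivatives of $\gamma\int\bar f$ and of $\ell/\upsilon$ are $-\frac12+o(1)$ and $-2$. Hence
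$$\gamma\int_{I_x}f_x=1+c_3\ell/\upsilon+O(d(x)),$$
where $c_3\to1/4$ does not depend on $x$. Integrating over $M$ gives
\begin{equation}\label{length}
\Big|K\int_{\rm good}\ell\,d\mu\Big|\le Ck\big(\delta+|1-\mu(M)|\big).
\end{equation}

\smallskip
\emph{Conclusion.} Let $\mathcal V=\E\|\Pi_x-\bar\Pi\|^2=\tr(\bar\Pi-\bar\Pi^2)$, and let $\delta'=\delta+m^2+|1-\mu(M)|$. Then
$$\mathcal V=\tr(S-S^2)-\tr\big((\mathrm{Id}-2\bar\Pi)R\big)+\|R\|^2 .$$
By \eqref{bad}, \eqref{good} and the second bound in \eqref{flux}, $\|R\|^2\le Ck\delta'$. Consider the middle term, and note that $0\le\bar\Pi\le\mathrm{Id}$ and $\|\bar\Pi\|^2\le k+1$. The matrix $R^s$ contributes $O(k\delta')$, by \eqref{bad} and the first bound in \eqref{flux}. So do the segments that are not good. For good segments write $\bar\Pi=\Pi_x+(\bar\Pi-\Pi_x)$. By \eqref{good} and \eqref{length} they contribute $O(k\delta'+\sqrt{k\delta'\mathcal V})$.

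With \eqref{trS} we obtain $\mathcal V\le Ck(\delta'+D)$. Hence $\|S-\Pi_x\|^2\le Ck(\delta'+D)$ for some $x$. The Clifford quadric of this $\Pi_x$ gives the required bound.
\end{proof}

\subsection{A weight function}
Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $v=1/100$. Let $G_0$ be the normal density with mean $2v(1+v)$ and variance $v$. Put
$$G=\frac{G_0}{1+v},\qquad w(r)=G_0(r)-2v\int_{-\infty}^rG_0+C_* ,$$
where $C_*$ is fixed in the next lemma. Then $w'=G'-rG$.

\begin{Lemma}\label{weight}
There is $C_*\in(0.005,0.007)$ such that the function
$$\Psi(\kappa,z,m)=(2\pi)^{-1/2}\int w(\sigma-m)\hat f_{\kappa,z}(\sigma)\,d\sigma\qquad(\kappa\ge0)$$
has a unique maximum point, at $(1,0,0)$. This maximum is nondegenerate and exceeds $0.39$. The function $w$ changes sign exactly once, from positive to negative, and $w>-0.015$.
\end{Lemma}

\begin{proof}
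Use \eqref{Vy}, and put $\varrho=\sqrt{v+V}$ and $r=(y-m-2v(1+v))/\varrho$. Then
$$\Psi=e^{-Vz^2/8}\sqrt V\,\big(\varphi(r)/\varrho-2v\Phi(r)+C_*\big).$$
As a function of $r$, the bracket has a unique and nondegenerate maximum at $r=-2v\varrho$, that is, at $y-m=2v(1-V)$. Call the maximal value $B(V)$. Then
$$2\sqrt V\,\frac d{dV}\big(\sqrt V\,B(V)\big)=C_*-2v\Phi(-2v\varrho)+v\varphi(2v\varrho)\varrho^{-3}.$$
Choose $C_*$ so that this vanishes at $V=1$. This gives $C_*=0.0059\ldots$ and $B(1)=0.392\ldots$. The $\varrho$-derivative of the right side is
$$\varphi(2v\varrho)\big(4v^2-3v\varrho^{-4}-4v^3\varrho^{-2}\big),$$
which is negative for $0<V\le2$. This proves the claims about $\Psi$. Finally, $w$ first increases and then decreases, and its limits are $C_*$ and $C_*-2v$.
\end{proof}

We now adapt $w$ to the dimension. Let $\tilde G$ be a primitive of $G$, and put
$$\mathcal K(r,u)=\tfrac12G(r)\big(\Gamma(r)+\Gamma(u)\big)-\lambda_*\tilde G(r)u .$$
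Integration by parts gives $\E[G(F)\la\nabla F,\nabla q\ra]=\lambda_*\E[\tilde G(F)q]$. Hence $\E\mathcal K(F,q)=\frac12\E[G(F)|\nabla U|^2]$, and in particular $\E\mathcal K(q,q)=0$. Define $w_n$, up to a constant, by
$$w_n'(r)=\partial_1\mathcal K(r,r)=G'\Gamma+\tfrac12G\Gamma'-\lambda_*rG .$$
We obtain the exact identity
\begin{equation}\label{ident}
\begin{split}
\E w_n(F)-\E w_n(q)&=\tfrac12\E\big[G(F)|\nabla U|^2\big]+\E\mathcal R,\\
\mathcal R&=\int_q^F\Big(\tfrac12G'(r)\big(\Gamma(r)-\Gamma(q)\big)-\lambda_*G(r)(r-q)\Big)dr .
\end{split}
\end{equation}
It holds for every Lipschitz function $F$ with $|\nabla F|^2=\Gamma(F)$.

Let $\Psi_n(\kappa,z,m)=\gamma\int w_n(\chi(\sigma-m))\bar f\,d\sigma$, and put $\bar w=\Psi_n(1,0,0)=\E w_n(q)$. Applying \eqref{ident} to $\chi(T_0-m)$ shows that $\partial_m\Psi_n=0$ at $(1,0,0)$. By \eqref{shift}, the derivative under a shift of the model also vanishes there. The $\kappa$-derivative of the mass tends to $-1/2$. So we can choose the constant in $w_n$ to make $\partial_\kappa\Psi_n$ vanish as well.

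With this choice $w_n\to w$ uniformly, and $\Psi_n\to\Psi$ in $C^2$ near $(1,0,0)$. By Lemma \ref{weight}, on a fixed neighborhood of this point,
\begin{equation}\label{local}
\Psi_n\le\bar w-c_4\big((\kappa-1)^2+z^2+m^2\big)
\end{equation}
for some absolute $c_4>0$.

\begin{Lemma}\label{upper}
There is an absolute constant $c_5>0$ such that
$$\E w_n(F)\le\bar w\,\mu(M)-c_5(\delta+m^2).$$
\end{Lemma}

\begin{proof}
Write $\tilde w(\sigma)=w_n(\chi(\sigma-m))$, so that $\tilde w\ge-1/50$. Apply Lemma \ref{morse} with $\omega=1/50+10^{-4}(1+\sigma_+^2)$. By \eqref{disint} we get $\E w_n(F)\le\int\mathcal W\,d\mu$, where
$$\mathcal W(x)=\gamma\int_\beta^\infty\tilde wf_x-10^{-4}\gamma\int_{\beta^+}^\infty(1+\sigma_+^2)f_x+0.03\,Q .$$
The integrals are omitted if $|I_x|=0$; in that case $\mathcal W\le0.09$. It suffices to show that $\bar w-\mathcal W$ is at least a constant times $d(x)+m^2$.

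\smallskip
{\bf Case 1}: $\Delta>1$. Since $w\le G_0+C_*$, we have $\mathcal W\le0.42\exp(-1)+0.09<0.25$, while $\bar w>0.39$.

\smallskip
{\bf Case 2}: $d(x)$ is below a small absolute constant $d_0$. Then $\beta$ is very negative, and $\tilde w\ge C_*/2$ on the part of the support of $f_x$ below $\beta$. By Lemma \ref{alg}(ii),
$$\mathcal W\le e^{-\Delta}\Psi_n+o(1)\Delta-10^{-4}\gamma\int_{\sigma\notin I_x}(1+\sigma_+^2)f_x .$$
Now apply \eqref{local}.

\smallskip
{\bf Case 3}: $\Delta\le1$ and $d(x)\ge d_0$. Suppose $\liminf(\mathcal W-\bar w)\ge0$ along some sequence of such points. Then $\kappa$ and $z$ stay bounded, for otherwise $\int f_x\to0$ along a subsequence. Pass to a limit, in which $Q=0$ and $m=0$. The sign pattern of $w$ gives
$$\int_\beta^\infty w\hat f_{\kappa,z}\le\max\Big\{0,\int w\hat f_{\kappa,z}\Big\},$$
strictly if $\beta$ is finite and the left side is positive. Lemma \ref{weight} forces $\Delta\to0$, $\kappa\to1$, $z\to0$ and $\beta\to-\infty$. The second term of $\mathcal W$ then forces $\beta^+\to\infty$. This contradicts $d(x)\ge d_0$.
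\end{proof}

\subsection{The final comparison}
Choose numbers $d_1\to0$ with $\delta/d_1\to0$. Let $\mathcal A\subset\Sp^{n+1}$ be the union of the segments with $d(x)\le d_1$. Its complement has normalized volume $O(\delta/d_1)=o(1)$. Put
$$D_{\mathcal A}=\E\big[1_{\mathcal A}|\nabla U|^2\big]-\lambda_*\E U^2,\qquad\bar G=\int G\varphi>0 .$$

\begin{Lemma}\label{lower}
If $\eps>0$, then $D_{\mathcal A}\ge-o(\eps^2)$ and
$$\E w_n(F)-\bar w\ge\tfrac12\bar G\,D_{\mathcal A}-o(\eps^2).$$
\end{Lemma}

\begin{proof}
Let $\phi=(-\mathsf L)^{-1}U$, so that $\E|\nabla\phi|^2\le\E U^2/\lambda_*$. By Bochner's formula, $|\nabla\phi|/\eps$ is bounded in $H^1$. Its square is therefore uniformly integrable, and
$$\lambda_*\E U^2=\lambda_*\E\big[1_{\mathcal A}\la\nabla U,\nabla\phi\ra\big]+o(\eps^2)\le\tfrac12\E\big[1_{\mathcal A}|\nabla U|^2\big]+\tfrac12\lambda_*\E U^2+o(\eps^2).$$
This is the first claim.

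The functions $(U/\eps)^2$ are also uniformly integrable, and $\eps\to0$. Since
$$\big|\mathcal R+\tfrac12G(F)U^2\big|\le o(1)U^2+C\min\{U^2,|U|^3\},$$
identity \eqref{ident} becomes
\begin{equation}\label{second}
\E w_n(F)-\bar w=\tfrac12\E\big[G(F)(|\nabla U|^2-U^2)\big]+o(\eps^2).
\end{equation}
It remains to replace $G(F)$ by $\bar G$. On the segments in $\mathcal A$, the density $\gamma1_{I_x}f_x$ tends to $\varphi$ in $L^1((1+\sigma^2)d\sigma)$, uniformly in $x$. Also $F\to\sigma$ locally uniformly. So we must show that $|\nabla U|^2$ and $U$ are almost constant along these segments.

Let $\Pi$ be the projection that defines $q$, and use the notation of Lemma \ref{hull}. The homogeneous quadratic extension of $U$ has Euclidean gradient
$$2N(aY-\Pi p)=2N\big(a(Y-\Pi Y)-b\,\Pi Y'\big).$$
The two terms on the right are orthogonal. Hence
$$|\nabla U|^2+\tfrac2nU^2=\tfrac2nN^2\big(a^2|Y-\Pi Y|^2+b^2|\Pi Y'|^2\big).$$
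The vectors $Y$ and $Y'$ are constant on a segment. The ratios $a/\sin\vartheta$ and $b/\cos\vartheta$ tend to $1$ locally uniformly and are bounded by $C(1+|\sigma|)$. Therefore
\begin{equation}\label{tilt}
\E\big[G(F)|\nabla U|^2\big]\ge\bar G\,\E\big[1_{\mathcal A}|\nabla U|^2\big]-o(\eps^2).
\end{equation}

Next, expanding $|\nabla(F-U)|^2=\Gamma(q)$ gives
$$2\chi'\,\partial_\sigma U=|\nabla U|^2+\Gamma(F)-\Gamma(q).$$
So $\E[1_{|T|\le R}|\partial_\sigma U|]=o(\eps)$ for each fixed $R$. It follows that $\E[(G(F)-\bar G)H(U/\eps)]\to0$ for every bounded Lipschitz function $H$. By uniform integrability,
$$\E[G(F)U^2]=\bar G\,\E U^2+o(\eps^2).$$
Combining this with \eqref{second} and \eqref{tilt} proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Since $1-e^{-\Delta}\le d(x)$, assumption \eqref{contra} gives $\mu(M)<1+o(1)\delta$. By Lemma \ref{upper}, $\E w_n(F)<\bar w$. In particular $F\ne q$, so $\eps>0$. Lemmas \ref{upper} and \ref{lower} give
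$$c_5(\delta+m^2)+\bar w\,(1-\mu(M))+\tfrac12\bar G\,D_{\mathcal A}\le o(\eps^2).$$
Here $1-\mu(M)\ge-o(1)\delta$ and $D_{\mathcal A}\ge-o(\eps^2)$. So for every admissible choice of $d_1$,
\begin{equation}\label{small}
\delta+m^2+|1-\mu(M)|+|D_{\mathcal A}|=o(\eps^2).
\end{equation}

Now that $\delta=o(\eps^2)$ is known, we can choose $d_1\to0$ with $\delta/d_1=o(\eps^2)$. We have
$$|\nabla U|^2\le2\Gamma(F)+2\Gamma(q)\le C(1+|F|)+o(1)U^2 .$$
By \eqref{disint}, the integral of $|\nabla U|^2$ over the complement of $\mathcal A$ is therefore $o(\eps^2)$. Thus $D=D_{\mathcal A}+o(\eps^2)=o(\eps^2)$. Lemma \ref{hull} and \eqref{small} now give $\eps^2=o(\eps^2)$, a contradiction. This proves Theorem \ref{key}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
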